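\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Fl}{\mathbf{F}_\ell}
\newcommand{\Alt}{\mathfrak{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\BM}{\mathrm{BM}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\newcommand{\sect}[1]{\par\bigskip\noindent{\bf #1}\ }
\newenvironment{stat}[1]{\par\medskip{\bf #1.}\ \itshape}{\par\medskip}
\newcommand{\pf}{{\sl Proof.}\ }
\newcommand{\done}{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\bf FINITE GROUPS WITH NO ABELIAN SUBGROUP OF INDEX AT MOST 2\\
ACT LINEARIZABLY ON $\C^3$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
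\end{center}

\noindent ABSTRACT. {\small Let $G$ be a finite group of polynomial
automorphisms of $\C^3$ that has no abelian subgroup of index at most 2.
We prove that $G$ is conjugate to a linear group. In particular, faithful
actions on $\C^3$ of non-solvable finite groups, of finite groups
containing the tetrahedral group, and of non-abelian groups of odd order
are linearizable.}

\sect{1. Introduction.}
In 1979 Kambayashi [Kam] conjectured that every algebraic action of a
reductive group on $\C^n$ becomes linear after a polynomial change of
coordinates, and he observed that this is so for $n=2$. Schwarz [Sc] found
counterexamples starting with $n=4$, and even the symmetric group on three
letters has a non-linearizable action on $\C^4$ [FrMJ]. For $n=3$ the
conjecture was proved for semisimple groups by Kraft and Popov [KrPo], for
$\C^*$ by Kaliman, Koras, Makar-Limanov, and Russell [KKMR], and for
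faithful actions of all infinite reductive groups by Kraft and Russell
[KrRu]. The last paper leaves the case of finite groups open. The results
for this case that we know of assume something about the action: that it
fixes a variable [KrRu], that it is an action on an affine line bundle over
a representation [KrKu], or that it consists of tame automorphisms [LaPr].
Our assumption concerns the abstract group only.

We apply the equivariant log minimal model program to a completion of
$\C^3$ (for an earlier use of Mori theory on affine threefolds see [Ki]).
There are three outcomes (Proposition 2.4). In the first one the group
normalizes a $\C_+$-action. A comparison of homology along the quotient
morphism, due to Kaliman [Kal], and Makar-Limanov's method of graded
derivations [ML] show that the curve over which the fibers split has at
most two points at infinity (Proposition 3.4). In the second one there is a
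semi-invariant polynomial whose general fibers are planes or quadrics, and
a similar comparison controls the special fibers (Proposition 4.2). In the
third one $\C^3$ degenerates to a cone over a log del Pezzo surface. The
link of this cone has no cohomology in degrees 1 and 2, and this forces the
surface to be $\PP(1,1,n)$ (Proposition 6.2). Smith theory then determines
the cone (Proposition 7.2). Together these facts give the following.

\begin{stat}{Theorem 1}
Let $G$ be a finite group of polynomial automorphisms of $\C^3$ that has
no abelian subgroup of index at most $2$. Then $G$ is conjugate, by a
polynomial automorphism, to a subgroup of $\mathrm{GL}_3(\C)$.
\end{stat}

\sect{2. Reduction to three cases.}
From now on $X=\C^3$, $A=\C[X]$, and $G$ is as in Theorem 1. Let $H$ be the
subgroup generated by the elements of odd order. It is normal in $G$, it
has no subgroup of index 2, and $G/H$ is a 2-group. By Smith theory
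[Bre, Ch.~III] the fixed locus of a finite $p$-group acting on $X$, which
is a smooth affine scheme, is $\Z/p$-acyclic. In particular it is nonempty
and connected, and in dimension one it is isomorphic to $\C$. For
singularities of pairs we follow [KoMo].

\begin{stat}{Lemma 2.1}
The group $H$ is not abelian.
\end{stat}

\pf Assume that $H$ is abelian, hence of odd order. Suppose first that $G$
has a fixed point, so that it embeds in $\mathrm{GL}_3$. The degrees of the
irreducible representations of $G$ divide $|G:H|$, whence
$G\subset\mathrm{GL}_2\times\mathrm{GL}_1$. Elements of odd order commute
in the image of $G$ in $\mathrm{PGL}_2$, so this image is cyclic or
dihedral. Then a subgroup of index at most 2 is diagonalizable, which is
excluded.

Thus $G$ has no fixed point. The fixed locus of a nontrivial Sylow subgroup
of $H$ is $G$-invariant, so it is neither a point nor a line. It is
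therefore a connected surface. The Sylow subgroup acts faithfully by
scalars on its normal bundle, and so is central in $G$. Hence
$G=H\times G_2$ for a 2-group $G_2$. But $G_2$ has a fixed point, and by
the previous argument it has an abelian subgroup of index at most 2. Then
so does $G$, a contradiction. \done

Call an irreducible $H$-variety {\em residual} if its function field is
$H$-isomorphic to the residue field of an $H$-invariant valuation of
$\C(X)$ over $\C$. This is a birational property, $X$ has it, and it passes
from a normal variety to any $H$-invariant prime divisor on it.

\begin{stat}{Lemma 2.2}
A point is not residual. On a residual $\PP^1$ the group $H$ acts through
the alternating group $\Alt_4$ or $\Alt_5$, so that every orbit has at
least four points.
\end{stat}

\pf Let an invariant valuation have residue field $\C$. For $g\in H$ the
residue of $g(a)/a$ depends only on the value of $a\in\C(X)^*$. This
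defines a homomorphism from $H$ to the character group of the value group.
It is injective, since each $g\ne1$ has an eigenvector in $\C(X)$ with
eigenvalue different from 1. This contradicts Lemma 2.1. Finally, $\Alt_4$
and $\Alt_5$ are the only finite subgroups of $\mathrm{PGL}_2$ with no
fixed point and no subgroup of index 2. \done

A {\em model} is a projective dlt pair $(Y,B)$ with a $G$-action and an
equivariant birational map to $X$, such that $B$ is reduced, $Y/G$ is
$\Q$-factorial, and every prime divisor of $U=Y\setminus B$ corresponds to
a divisor of $X$. The elements of $A$ are then regular on $U$, and the
birational morphism $U\to X$ contracts no divisor. As $X$ is smooth, it is
an open embedding by purity of the exceptional locus. A smooth equivariant
completion of $X$ with simple normal crossing boundary is a model. If it
dominates $\PP^3$, then $K_Y+B$ has degree $-3$ on a general line, and so
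is not pseudo-effective.

Take any model with $K_Y+B$ not pseudo-effective. This divisor is the
pull-back of the log canonical divisor of a pair on $Y/G$, which is a limit
of the klt pairs given by $(1-\varepsilon)B$. By [BCHM, Cor.~1.3.3] the
minimal model program for that pair, with scaling of an ample divisor, ends
with a Mori fiber space. Normalize all its steps in $\C(X)$. Discrepancies
do not decrease, and they increase over the locus where a step is not an
isomorphism [KoMo, Lemma 3.38]. Hence the resulting pairs are models, and
each step is an isomorphism at the generic point of every lc center of its
target. We arrive at a model, which we call {\em final}, with an
equivariant morphism $\rho:Y\to T$ such that the fibers are connected,
$\dim T<3$, the divisor $-(K_Y+B)$ is $\rho$-ample, and all $G$-invariant
divisors are numerically proportional over $T$. Since $U$ contains no
complete curves, $B$ is $\rho$-ample as well.

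\begin{stat}{Lemma 2.3}
There is a final model for which $\dim T>0$ or $B$ is irreducible.
\end{stat}

\pf Let $T$ be a point and $B=B_1+\dots+B_k$ with $k\ge2$. Because
$-(K_Y+B)$ is ample, every union of lc centers is connected, and an
intersection of lc centers is a union of lc centers [Fu, Th.~8.1 and 9.1].
So there is a unique minimal lc center $Z$, and it lies in every $B_i$. The
pair has simple normal crossings at the generic point of $Z$, and $k$ is
the codimension of $Z$. If $k=3$ and $H$ preserves each $B_i$, then $Z$ is
a residual point. Hence either $G$ permutes the $B_i$ transitively, or
$k=2$ and both components are invariant.

Let $E$ be the divisor obtained by blowing up the generic point of $Z$.
Applying [BCHM, Cor.~1.4.3] on $Y/G$ we get an equivariant birational
morphism $\nu:Y'\to Y$ whose only exceptional divisor is $E$, with $Y'/G$
being $\Q$-factorial of Picard number 2. As $-E$ is $\nu$-ample, $\nu$ is
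the usual blow-up over the generic point of $Z$. Put $B'=E+\sum B_i'$,
where $B_i'$ is the strict transform of $B_i$. Then
$K_{Y'}+B'=\nu^*(K_Y+B)$, and $(Y',B')$ is a model with no lc center
contained in all the $B_i'$.

Run the program from it, and suppose that the base of the final model
$(Y'',B'')$ is again a point. Then exactly one $G$-orbit of divisors has
been contracted. This orbit consists of some of the $B_i'$, for otherwise
the minimal lc center of $(Y'',B'')$ would give an lc center in all the
$B_i'$. In the transitive case $B''=E$ and we are done. In the other case
$aB_1-bB_2$ is the divisor of a function for some positive integers $a,b$.
This function has order $a-b$ along $E$. It is a nonconstant unit on
$Y''\setminus B''$, so its orders along the two components of $B''$ have
opposite signs. Thus $(a,b)$ is replaced by a pair of positive integers
$(a-b,b)$ or $(a,b-a)$, and we conclude by induction on $a+b$. \done

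\begin{stat}{Proposition 2.4}
At least one of the following holds.

{\rm (a)} The kernel of a nonzero locally nilpotent derivation of $A$ is
$G$-invariant.

{\rm (b)} There is a final model with $T=\PP^1$ for which $\rho$ is given
by a $G$-semi-invariant polynomial $f\in A$.

{\rm (c)} There is a final model for which $T$ is a point, $B$ is
irreducible, and $U=X$.
\end{stat}

\pf Take the model of Lemma 2.3. If $T$ is a point, then $U$ is affine and
has only constant units. Hence $U=X$, which is (c).

Let $\dim T=2$. A general fiber is $\PP^1$ and meets $B$ once, so $X$
contains an open set $T_0\times\C$ with $T_0\subset T$ affine and open. Its
complement is the zero set of a polynomial $h$, and $h\in\C[T_0]$ since it
is a unit on $T_0\times\C$. Differentiation along the second factor,
multiplied by a power of $h$, is a locally nilpotent derivation of $A$ with
kernel $A\cap\C(T)$. This is (a).

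Let $\dim T=1$. Then $T=\PP^1$ and $\rho=(f_0:f_1)$ for coprime polynomials
whose span is $G$-invariant. Suppose that $f_0$ and $f_1$ are algebraically
independent. A general fiber of $\rho|_U$ is a smooth affine surface of
negative logarithmic Kodaira dimension, so it contains an open cylinder
[MiSu]. The function $f_1$ has no zeros on this fiber, and so is constant
on the lines of the cylinder. Hence the components of a general fiber of
$(f_0,f_1):X\to\C^2$ are affine lines. Since the affine line has no
nontrivial forms in characteristic zero,
$A\otimes_{\C[f_0,f_1]}\C(f_0,f_1)=K[t]$, where $K$ is the algebraic
closure of $\C(f_0,f_1)$ in $\C(X)$. A multiple of $d/dt$ gives (a).

If $f_0$ and $f_1$ are algebraically dependent, they belong to $\C(T)$.
Choose a coordinate $f$ on $T$ whose pole is a pole of one of them. Then
$f$ is integral over $A$, so $f\in A$. The group $G$ acts on $f$ by affine
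substitutions, and after adding a constant to $f$ we get (b). \done

\sect{3. Normalized $\C_+$-actions.}
In this section and the next one, cohomology and Borel--Moore homology have
rational coefficients. The normalization of a variety $E$ is denoted by
$E^\nu$.

\begin{stat}{Lemma 3.1}
For a reduced divisor $E\subset X$ the boundary map
$H^2(X\setminus E)\to H_3^{\BM}(E)$ is an isomorphism. For every open
$E'\subset E$ there is a natural injection
$H^1((E')^\nu)\to H_3^{\BM}(E')$.
\end{stat}

\pf The first claim follows from Poincar\'e duality and
$H_4^{\BM}(X)=H_3^{\BM}(X)=0$. For the second, take the cap product with
the fundamental class and push it forward. Restricting the result to the
smooth locus of $E'$ recovers the restriction of the original class. On a
normal variety, restriction to a dense open set is injective on $H^1$.
\done

Assume now case (a). We recall some standard facts, for which see [Fr]. The
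derivation $\partial$ can be taken irreducible, that is, with $\partial A$
in no proper principal ideal. It is then determined by its kernel
$A^\partial$ up to a scalar, so $g\partial g^{-1}=\chi(g)\partial$ for a
character $\chi$ of $G$. By Miyanishi's theorem $A^\partial=\C[u,v]$, and
by [Kam] we may suppose that $G$ acts linearly on $u,v$. Let
$\pi:X\to S=\Spec A^\partial$ be the quotient morphism. As $A^\partial$ is
factorially closed in $A$, the preimage of an irreducible curve is reduced
and irreducible and dominates that curve. Hence no fiber contains a
surface, and $\pi$ is flat.

Choose $t\in A$ with $h=\partial t\in A^\partial\setminus0$. Then
$A[1/h]=A^\partial[1/h][t]$. Let $\Gamma_i=\{h_i=0\}$ be the components of
$\Gamma=\{h=0\}\subset S$, with $h_i$ irreducible, and put
$E=\pi^{-1}(\Gamma)$. Since $\partial$ is irreducible, it induces a nonzero
derivation of $A\otimes_{A^\partial}\C(\Gamma_i)$. This ring is therefore a
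polynomial ring in one variable over the kernel $K_i$ of that derivation,
and $K_i$ is a finite extension of $\C(\Gamma_i)$, say of degree $d_i$. Let
$Z$ be the disjoint union of the normalizations of the $\Gamma_i$ in the
fields $K_i$. It is a smooth affine curve, and $E^\nu\to\Gamma$ factors
through it. The next proof follows the method of [Kal, Prop.~3.2].

\begin{stat}{Lemma 3.2}
Let $\Gamma$ have $b$ analytic branches at a point $s\in\Gamma$, let
$Z_s\subset Z$ be the preimage of $s$, and let $\pi^{-1}(s)$ have $n$
irreducible components. Then $|Z_s|-b\le n-1$.
\end{stat}

\pf Since $Z$ is affine, some subspace of $H^1(Z\setminus Z_s)$ is mapped
isomorphically onto $\Q^{Z_s}$ by taking residues. By Lemma 3.1 each
$\alpha$ in this subspace gives a class in
$H_3^{\BM}(E\setminus\pi^{-1}(s))$. The obstruction to extending this class
to $E$ lies in $H_2^{\BM}(\pi^{-1}(s))=\Q^n$. So the $\alpha$ that extend
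form a space of dimension at least $|Z_s|-n$.

By Lemma 3.1 an extension is the boundary of a class in
$H^2(X\setminus E)=\pi^*H^2(S\setminus\Gamma)$. Take a smooth dense open
set $\Gamma^*\subset\Gamma\setminus s$, with preimage $Z^*\subset Z$, over
which $E$ is $Z^*\times\C$. The divisor $\pi^*\Gamma$ is reduced, so
residues commute with $\pi^*$. Hence $\alpha|_{Z^*}$ is the pull-back of
the residue $\beta\in H^1(\Gamma^*)$ of a class on $S\setminus\Gamma$. As
$\beta$ comes from $H_1^{\BM}(\Gamma)$, its residues at the $b$ branches
through $s$ have sum zero. They determine the residues of $\alpha$, whence
$|Z_s|-n\le b-1$. \done

Put $\cF_m=\ker\partial^{m+1}$ and $I_m=\partial^m\cF_m$. This is an ideal
of $A^\partial$ containing $h^m$. The map
$a\mapsto(\partial^ma/m!)\sigma^m$ identifies the graded ring of the
filtration $\cF$ with $R=\bigoplus I_m\sigma^m\subset A^\partial[\sigma]$.
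Let
$$\theta_i=\inf_{m\ge1}\ \ord_{\Gamma_i}(I_m)/m .$$

\begin{stat}{Lemma 3.3}
The numbers $\theta_i$ are rational, and for some $N>0$ the ring $R$
contains $w=\sigma^N\prod h_i^{N\theta_i}$.
\end{stat}

\pf Fix $s\in\Gamma$ and keep the notation of Lemma 3.2. Let $\cO$ be the
completed local ring of $S$ at $s$, let
$\hat A=A\otimes_{A^\partial}\cO$, and let $\hat X=\Spec\hat A$. This is a
regular integral scheme, and $\hat A[1/h]=\cO[1/h][t]$ is factorial. So
$\Pic\hat X$ is generated by the components of $\{h=0\}$, which correspond
to the points of $Z_s$. The equations of the $b$ branches give $b$
independent relations. By Lemma 3.2 the rank of $\Pic\hat X$ is less than
$n$.

Let $L_1,\dots,L_n$ be the components of the closed fiber and $m_j$ their
multiplicities. Take a general point $p_j\in L_j$ and a function that
vanishes at $p_j$ but not on all of $L_j$. Since $\cO$ is henselian, its
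zero divisor has an open and closed part $P_j$ that is finite over $\cO$
and meets the closed fiber only at $p_j$. The $P_j$ are disjoint, and some
nontrivial combination $\sum k_jP_j$ is the divisor of a rational function
$F$. This $F$ is a morphism $\hat X\to\PP^1$. Replacing it by $1/F$ if
necessary, we may assume that its degree $N_s>0$ as a rational function of
$t$ equals the degree of its zero divisor over $\cO$.

The closed fiber is Cohen--Macaulay. So if an effective divisor meets it in
a finite scheme, then the finite part of this divisor is flat over $\cO$,
and its degree is the length of that scheme. Applying this to $\{F=c\}$ for
a general $c\in\C$, and to $\{F=0\}$, we obtain
$$\sum_j m_j\deg(F|_{L_j})\ \le\ N_s\ =\
\sum_{k_j>0}m_j\ord_{p_j}(F|_{L_j})\ \le\
\sum_{k_j>0}m_j\deg(F|_{L_j}).$$
If $k_j<0$, then $F|_{L_j}$ is not constant, which contradicts these
inequalities. Thus $F\in\hat A$, and $\hat A/F\hat A$ is a finite
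$\cO$-module.

It follows that $\hat A=\cF_e\otimes\cO+F\hat A$ for some $e$. Let
$\varphi\sigma^{N_s}$ be the leading form of $F$. Then
$I_m\cO=\varphi I_{m-N_s}\cO$ for $m>e$, so $R\otimes\cO$ is a finite
module over $\cO[\varphi\sigma^{N_s}]$. Hence for $a\in I_m$ the fraction
$a^{N_s}/\varphi^m$ is integral over $\cO$, and belongs to $\cO$. Also
$\varphi\in I_{N_s}\cO$. Therefore $\varphi$ has order exactly
$N_s\theta_i$ on every branch of $\Gamma_i$ at $s$, and it has no other
zeros.

In particular all $\theta_i$ are rational. Let $N_0$ be a common
denominator, and consider the ideals
$J_k=I_{kN_0}/\prod h_i^{kN_0\theta_i}$ of $A^\partial$. We have just seen
that $J_{N_s}$ does not vanish at $s$, and $J_1$ has no zeros outside
$\Gamma$. As $J_kJ_l\subset J_{k+l}$, some $J_k$ is the unit ideal. \done

\begin{stat}{Proposition 3.4}
Let $\Gamma'$ be the union of the $\Gamma_i$ with $d_i>1$. Then the closure
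of $\Gamma'$ in $\PP^2\supset S$ has at most two points at infinity.
\end{stat}

\pf By Lemma 3.3 the ring $R$ lies between $A^\partial[w]$ and its integral
closure
$$\tilde R=\bigoplus_{m\ge0}
\Bigl(\prod h_i^{\lceil m\theta_i\rceil}\Bigr)A^\partial\sigma^m$$
in $\C(u,v,\sigma)$. So $R$ is finitely generated with normalization
$\tilde R$, and $\Spec\tilde R\to S\times\C_w$ is the quotient by the group
$\mu_N$ acting on $\sigma$.

One of the three partial derivatives of $A$, call it $\delta$, is nonzero
on $A^\partial$. As a derivation of $\C(u,v)[t]$ it raises the degree in
$t$ by a bounded amount. Hence, as in [ML], it induces a nonzero
homogeneous locally nilpotent derivation $\bar\delta$ of $R$, and the
degree of $\bar\delta$ is nonnegative. The corresponding $\C_+$-action
lifts to $\Spec\tilde R$, where it is normalized by $\mu_N$. It preserves
the ideal of elements of positive degree, which is the radical of $(w)$. So
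$w$ has no zeros on a general orbit, and $\bar\delta w=0$.

The kernel of $\bar\delta$ is graded, algebraically closed in $R$, and of
transcendence degree 2. Take in it an element $y$ of some degree $m$ that
is algebraically independent of $w$. Then $y^N/w^m$ is a nonconstant
element of $A^\partial\cap\ker\bar\delta$. Hence this intersection contains
a polynomial $x(u,v)$ whose general fiber $C$ is smooth and irreducible. A
general fiber of $(x,w)$ on $\Spec\tilde R$ is a disjoint union of orbits,
and its quotient by $\mu_N$ is $C$. Let $O\simeq\C$ be one of these orbits.
Then $O\to C$ is the quotient by the stabilizer of $O$ in $\mu_N$, which
acts faithfully. So $C\simeq\C$, and $O\to C$ has at most one branch point.
In particular, the leading form of $x$ vanishes at only one point $p$ of
the line at infinity. A place at infinity of any curve, at which $x$ stays
bounded, is centered at $p$.

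Consider a component $\Gamma_i$ of $\Gamma'$ on which $x$ is not constant.
We claim that $\theta_i\notin\Z$. Otherwise, over the local ring $\cO_i$ of
the generic point of $\Gamma_i$ we have
$\tilde R\otimes\cO_i=\cO_i[\sigma']$ with $\sigma'=h_i^{\theta_i}\sigma$.
The divisor $\{h_i=0\}$ of $\Spec\tilde R$ is irreducible, and $O$ meets it
without lying in it. So it is not contained in the zero set of the
conductor of $R\subset\tilde R$, since that set is $\C_+$-invariant. The
conductor is homogeneous, whence
$R_m\otimes\cO_i=\cO_i(\sigma')^m$ for all large $m$. Let $k$ be an
algebraic closure of $\C(\Gamma_i)$. All $R_m\otimes\cO_i$ are free, so
$R\otimes k$ is the graded ring of $A\otimes k$. Thus two elements of large
degree in $A\otimes k$ have a nonzero product. But $A\otimes k$ is a
product of $d_i>1$ polynomial rings, each containing elements of
arbitrarily large degree. This proves the claim.

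Since $\theta_i\notin\Z$, the cover $\Spec\tilde R\to S\times\C$ is
ramified over $\Gamma_i\times\C$. Every point over $\Gamma_i$ then has a
nontrivial stabilizer in $\mu_N$, and every point of $C\cap\Gamma_i$ is a
branch point of $O\to C$. Hence there is at most one such component
$\Gamma_i$, and $x$ has degree one on it. So $x$ is unbounded at no more
than one place of $\Gamma'$, and all other places at infinity are centered
at $p$. \done

\begin{stat}{Proposition 3.5}
In case {\rm (a)} the action of $G$ is linearizable.
\end{stat}

\pf The action on $u,v$ and the character $\chi$ embed $G$ in
$\mathrm{GL}_2\times\mathrm{GL}_1$, because an element of the kernel is a
translation of $t$ of finite order. If $\Gamma'\ne\emptyset$, then by
Proposition 3.4 a subgroup of index at most 2 fixes a point at infinity of
$S$, and so is abelian. Hence all $d_i=1$.

With $\cO_i$ as above, choose $t_i\in\cF_1\otimes\cO_i$ so that
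$\partial t_i$ has the least possible order. If this order were positive,
the residue of $t_i$ would lie in $K_i=\C(\Gamma_i)$. We could then
subtract an element of $\cO_i$ from $t_i$ and divide by $h_i$. So all
$\theta_i=0$, and $1\in I_N$ by Lemma 3.3. In particular $\partial z=1$ for
some $z\in A$. Replacing $z$ by the average of the $\chi(g)g(z)$ we make it
semi-invariant, and $A=\C[u,v,z]$. \done

\sect{4. Semi-invariant polynomials.}
Assume case (b). Let $N$ be the kernel of the action of $H$ on $f$. It is
normal in $G$, and $H/N$ is cyclic. Let $(\bar F,C)$ be a general fiber of
$(Y,B)$, and put $F=\bar F\setminus C$.

\begin{stat}{Lemma 4.1}
The pair $(\bar F,C)$ is a plane with a line or a smooth quadric with a
smooth plane section, and $F$ is a whole fiber of $f:X\to\C$. All
polynomials $f-c$ are irreducible. The group $N$ acts on $C$ through
$\Alt_5$, $\Alt_4$, or the Klein four-group, and in the last case $H$
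permutes the three involutions transitively.
\end{stat}

\pf The curve $C$ is ample, hence connected. By adjunction its components
are smooth rational curves, on each of which the different has degree less
than 2. A node of $C$ contributes 1 to this degree, and a singular point of
$\bar F$ contributes at least $1/2$. Thus $C$ has at most two components.
Suppose there are two. They lie on different components of $B$, as the
latter are normal, and $H$ preserves both. The nodes then sweep out a
residual section of $\rho$, on which $H$ acts through a cyclic group. This
contradicts Lemma 2.2.

So $C\simeq\PP^1$, and it carries at most three singular points of
$\bar F$. Replace the horizontal component of $B$ by a smooth relatively
minimal $H$-surface over $T$, which is a conic bundle. Its fiber $C_0$ over
$f=0$ is smooth, since a node would be a residual point. Hence $H$ acts on
$C_0$ through $\Alt_4$ or $\Alt_5$, which gives the statement about $N$.
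The singular points of the surfaces $\bar F$ specialize to an invariant set
of at most three points of $C_0$, so there are none.

Now $\bar F$ is smooth and $-K_{\bar F}\equiv\lambda C$ with $\lambda>1$.
So $\bar F$ is a del Pezzo surface without $(-1)$-curves. Besides the two
stated pairs, only a plane with a conic is possible, and it is excluded
because $K_F$ is trivial. In particular $F$ has only constant units. An
irreducible polynomial without zeros on a general $F$ therefore lies in
$\C[f]$. This applies to the factors of $f-c$ and to the equations of
divisors in $X\setminus U$. As $F$ is affine, its complement in the fiber
of $f$ is a divisor, and so is empty. \done

The rescaling of fiberwise linear functions in the next proof is modeled on
the treatment of families of planes in [KrRu, \S3].

\begin{stat}{Proposition 4.2}
In case {\rm (b)} the action of $G$ is linearizable.
\end{stat}

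\pf Put $K=\C(f)$, $A_K=A\otimes_{\C[f]}K$, and $E_c=f^{-1}(c)\subset X$.
We first show that
$$H^1(E_c^\nu)=0\quad\text{for all }c\in\C.\eqno(1)$$
Outside a finite set $\Sigma\ni c$ the map $f$ is a fiber bundle whose
fiber is homotopy equivalent to a point or to $S^2$. Hence
$H^2(X\setminus f^{-1}(\Sigma))$ is the space of monodromy invariants in
$H^2(F)$. In the quadric case the monodromy interchanges the two rulings,
since otherwise the factorial ring $A_K$ would have a Picard group of rank
one. So this space is zero, and (1) follows from Lemma 3.1.

The sections of $\cO(B)$ on the generic fiber form a $G$-invariant
$K$-subspace of $A_K$, of dimension 3 or 4, that generates $A_K$. By Lemma
4.1, as an $N$-module it is $K\oplus\bigoplus_jK\otimes L_j$, where the
$L_j$ are distinct nontrivial irreducible complex representations. Indeed,
there is just one $L_j$, unless $F$ is a quadric and $N$ acts on $C$
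through the four-group. In that case the $L_j$ are three distinct
characters permuted transitively by $H$.

The embedding $L_j\to A_K$ is unique up to a factor in $K^*$. Choose it so
that its image lies in $A$ but in none of the ideals $(f-c)A$. This
determines the image. Hence $L=\bigoplus L_j\subset A$ is $G$-invariant,
$N$ acts faithfully on it, and it restricts injectively to every $E_c$. In
the plane case $A_K$ is the symmetric algebra of $K\otimes L$. In the
quadric case the center of the quadric is fixed by $N$, so there is one
relation
$$\sum_j a_j(f)\,q_j=p(f).\eqno(2)$$
Here $q_j$ is a nondegenerate invariant quadratic form on $L_j^*$, and
$a_j,p$ are nonzero polynomials without a common root.

Let $D_c$ be the closure of the image of $E_c$ in $L^*$. It is irreducible
and $N$-invariant, and it spans $L^*$. So the noncyclic group $N$ acts
faithfully on it. Thus $D_c$ is not a point. It is not a curve either,
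because by (1) the normalization of this curve would be $\C$. In the plane
case, then, $D_c=L^*$.

In the quadric case $D_c$ is not a plane, since an invariant plane would
contain the origin. So (2) defines an irreducible quadric for $f=c$, and
this quadric is $D_c$. If its quadratic part were degenerate, it would be
$\C^*\times\C$, contrary to (1). Hence all $a_j$ are constant.

In both cases $X'=\Spec\C[f,L]$ is normal, $X\to X'$ is an isomorphism over
$K$, and each fiber of $f$ on $X'$ is dominated by the corresponding $E_c$.
So every element of $A$ is regular in codimension one on $X'$, and $X=X'$.
This settles the plane case. In the quadric case $p$ has simple roots, as
$X$ is smooth, and the Euler characteristic of $X$ is $2-\deg p$. Hence
$\deg p=1$ and $A=\C[L]$. \done

\sect{5. The cone at infinity.}
From here on we assume case (c). Then $(Y,B)$ is plt, and $B$ generates the
class group of $Y$. Filter $A$ by the order of pole along $B$, and let $R$
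now denote the graded ring of this filtration. It is a domain on which $G$
acts faithfully. Put
$$W=\Spec\bigoplus_{m\ge0}H^0(Y,mB)\,\tau^m,\qquad
W_0=\{\tau=0\}=\Spec R,\qquad P=\Proj R=B.$$
Note that $W\setminus W_0=X\times\C^*$.

\begin{stat}{Lemma 5.1}
The threefold $W_0$ is klt and $K_{W_0}\sim0$. There is an ample
$\Q$-divisor $\Lambda$ on $P$ with
$R=\bigoplus H^0(P,\lfloor m\Lambda\rfloor)$. Write its fractional part as
$\sum(b_i/k_i)\Delta_i$ in lowest terms, and put
$\Delta=\sum(1-1/k_i)\Delta_i$. Then $(P,\Delta)$ is klt, $-(K_P+\Delta)$
is ample, and $b_2(P)=1$.
\end{stat}

\pf For a sufficiently divisible $e$, the variety $W/\mu_e$ is the usual
cone over $(Y,eB)$. Together with the cone over $B$ it is a plt pair
[Ko13, Lemma 3.1]. The quotient map is \'etale in codimension one, so
$(W,W_0)$ is plt, and the Cartier divisor $W_0$ is normal and klt
[KoMo, 5.20, 5.50, 5.51]. As $\tau$ is prime and $X\times\C^*$ is
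factorial, $W$ is factorial. Hence $K_{W_0}\sim0$.

The divisor $\Lambda$ is given by Demazure's description of normal graded
rings [De]. The cone over $\Delta$ is the branch divisor of
$W_0\to W_0/\mu_e$, with the usual coefficients. So [KoMo, 5.20] and
[Ko13, Lemma 3.1] give the claims on $(P,\Delta)$. Finally,
$H^2(Y,\Q)=\Pic(Y)\otimes\Q=\Q$, and this group maps onto $H^2(P,\Q)$
because $H^3_c(X,\Q)=0$. \done

Let $W^*$ and $W_0^*$ be the complements of the vertex, and let $M$ and
$M_0$ be their quotients by the positive real numbers. These links are
compact, and $M\setminus M_0=X\times S^1$.

\begin{stat}{Lemma 5.2}
For every prime $\ell$ one has $H^1(M_0,\Fl)=H^2(M_0,\Fl)=0$.
\end{stat}

\pf All coefficients are $\Fl$, and $j=1,2$. Since
$H_c^{j+1}(X\times S^1)=0$, it suffices to prove that $H^j(W^*)=0$. The
variety $W^\circ=W^*\setminus\mathrm{Sing}\,W_0$ is smooth. In the Gysin
sequence
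$$0\to H^1(W^\circ)\to H^1(X\times\C^*)\to H^0(W_0\cap W^\circ)\to
H^2(W^\circ)\to H^2(X\times\C^*)=0$$
the residue map is an isomorphism, because $\tau$ has a simple zero along
$W_0$. So $H^j(W^\circ)=0$.

By the $\C^*$-action, $W^*$ is locally the product of a disc and a
three-dimensional germ. At a point outside $W^\circ$, the function $\tau$
cuts on this germ a Gorenstein klt surface singularity, that is, a Du Val
point. Hence the germ is smooth or an isolated hypersurface singularity,
and its link is simply connected [Mil, Th.~5.2]. The Leray spectral
sequence of $W^\circ\subset W^*$ now shows that $H^j(W^*)$ injects into
$H^j(W^\circ)$. \done

By Lemma 5.1, $P$ is a del Pezzo surface of Picard number one with quotient
singularities. In particular it is rational and simply connected, and
$H^2(P,\Z)=\Z$. Let $\tilde P$ be its minimal resolution,
$\mathcal E\subset\Pic\tilde P$ the lattice of exceptional curves, and
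$\mathcal E'$ its saturation. Then
$D=\mathcal E^*/\mathcal E=\bigoplus_xD_x$, where $D_x$ is the abelianized
local fundamental group of the singular point $x$. Put
$$\Theta=H^3(P,\Z)=H_1(P\setminus\mathrm{Sing}\,P,\Z)
=\mathcal E^*/(\mathcal E')^*.$$
The lattice $\Pic\tilde P$ is unimodular and the orthogonal complement of
$\mathcal E'$ has rank one, so $(\mathcal E')^*/\mathcal E'$ is cyclic.
Therefore
$$D\ \text{has a filtration with quotients isomorphic to}\ \Theta,\
\text{a cyclic group, and}\ \Theta.\eqno(3)$$

For $x\in P$ let $r(x)$ be the order of the stabilizer in $\C^*$ of a point
of $W_0^*$ over $x$. It is the least $r>0$ for which $r\Lambda$ is an
integral Cartier divisor at $x$ [Ko04, Th.~7]. Given a prime $\ell$, let
$P_e$ be the locally closed set where $\ell$ divides $r(x)$ exactly $e$
times. We call the $P_e$ the {\em $\ell$-strata}. They are $G$-invariant,
and so is $\Delta$. For a finite abelian group $\Theta$ we write
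$\rk_\ell\Theta=\dim\Theta/\ell\Theta$. The next lemma is a variant, for
singular links, of Koll\'ar's computations for five-dimensional Seifert
bundles [Ko05].

\begin{stat}{Lemma 5.3}
The $\ell$-strata have exactly $1+\rk_\ell\Theta$ compact connected
components in total. If $\Theta=0$, then $H^1_c(P_e,\Fl)=0$ for all $e$.
\end{stat}

\pf The fibers of $\psi:M_0\to P$ are the orbits of a circle action.
Evaluation on the loops given by this action identifies $R^1\psi_*\Z$ with
the subsheaf of $\Z$ whose stalks are $r(x)\Z$. Hence $R^1\psi_*\Fl$ is the
direct sum of the constant sheaves $\Fl$ on the $P_e$, extended by zero;
the summand for $P_e$ is generated by $\ell^e$. By Lemma 5.2 and the Leray
spectral sequence, $\bigoplus H^0_c(P_e,\Fl)$ is isomorphic to
$H^2(P,\Fl)$, and $\bigoplus H^1_c(P_e,\Fl)$ injects into $H^3(P,\Fl)$. The
last two groups on $P$ have dimensions $1+\rk_\ell\Theta$ and
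$\rk_\ell\Theta$. \done

\sect{6. The boundary surface.}

\begin{stat}{Lemma 6.1}
An $H$-fixed point $o\in P$ is of type $\frac1n(1,1)$ for some $n\ge1$, and
it does not lie on $\Delta$.
\end{stat}

\pf Write the germ of $P$ at $o$ as $\C^2/\Pi$, where $\Pi$ acts freely
outside the origin. The lifts of the elements of $H$ form a finite group,
which we may suppose linear. Blowing up the origin gives a residual curve
$\PP^1/\Pi$. The branch locus of $\PP^1\to\PP^1/\Pi$ is invariant and has
at most three points. By Lemma 2.2 it is empty, so $\Pi$ consists of
scalars. If $o\in\Delta$, the preimage of $\Delta$ in $\C^2$ has at least
four tangent directions. Its multiplicity is then at least 2, which is
impossible for a klt pair. \done

We use two facts about quotient singularities. First, a del Pezzo surface
of Picard number one with such singularities has at most four singular
points [Be, Th.~1.1]. Second, the list of local groups in [Bri] shows the
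following. The odd part of $D_x$ is always cyclic. If $x$ is not Du Val,
then $D_x\ne0$; moreover $D_x$ is cyclic if it is a 2-group, and it has
order 2 or 4 only for the type $\frac14(1,1)$.

\begin{stat}{Proposition 6.2}
The surface $P$ is isomorphic to $\PP(1,1,n)$ for some $n\ge1$.
\end{stat}

\pf Suppose first that $H$ fixes all singular points. By Lemma 6.1 it acts
trivially on $\Pic\tilde P$. If $\tilde P\ne\PP^2$, a birational morphism
from $\tilde P$ to a Hirzebruch surface is then equivariant, and $H$
preserves the ruling. A point blown up by this morphism would be a fixed
point on a residual fiber. So $\tilde P$ is itself a Hirzebruch surface,
and we are done.

Otherwise there is an $H$-orbit $\Xi$ of $m=3$ or 4 singular points, and at
most one further singular point $o$. The latter is fixed, say of type
$\frac1n(1,1)$. We derive a contradiction in three steps.

{\sl Step 1: if $o$ exists, then $n\le3$.} Let $P_1\to P$ resolve $o$, with
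exceptional curve $E$. The pull-back $K_{P_1}+(1-2/n)E$ of $K_P$ is
negative on the second extremal ray of $P_1$, so this ray can be contracted
$H$-equivariantly. If a curve $C$ is contracted birationally, then
$K_{P_1}\cdot C\ge-1$. Also $C$ meets the residual curve $E$ in a nonempty
invariant set, so $E\cdot C\ge4$. If we get a fibration with general fiber
$C$, then $K_{P_1}\cdot C=-2$. The image of $\Xi$ in the base is an orbit
of at most three points. So the group $\Alt_4$ or $\Alt_5$ acting on $E$
acts on the base with a kernel of order at least 4, and again
$E\cdot C\ge4$. In both cases $4(1-2/n)<2$, as claimed.

Noether's formula now shows that the points of $\Xi$ are not Du Val points
with three or more exceptional curves, for then $K_P^2\le0$. In particular
$D_x\ne0$ for $x\in\Xi$.

{\sl Step 2: for $x\in\Xi$ the group $D_x$ is a cyclic $2$-group, $m=3$,
and $\rk_2\Theta=2$.} Let the prime $\ell$ divide $|D_x|$. Any two curves
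on $P$ meet, so at most one compact component of the $\ell$-strata has
positive dimension. The others are points, which we call {\em isolated}. At
a smooth point $r$ is the least common multiple of the $k_i$ for the curves
$\Delta_i$ through it, so isolated points are singular. Put $\epsilon=1$ if
$o$ exists and is isolated, and $\epsilon=0$ otherwise. If $\epsilon=1$,
then $\ell$ divides $n$. Hence $\rk_\ell D\ge3+\epsilon$. If the points of
$\Xi$ were not isolated, Lemma 5.3 would give
$\rk_\ell\Theta\le\epsilon$, and (3) would give
$\rk_\ell D\le1+2\epsilon$. So they are isolated, and
$$\rk_\ell\Theta\ge m-1+\epsilon\ge2.\eqno(4)$$

The cover of $P$ with group $\Theta$, \'etale over the smooth locus, is
again a del Pezzo surface with quotient singularities. It is rational, so
every element of $\Theta$ has a fixed point on it by the holomorphic
Lefschetz formula. Thus $\Theta$ is the union of the images of the local
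groups, of which there are at most four.

Let $\ell$ be odd. Then $\Theta$ has at most one subgroup of order $\ell$
for each singular point whose local group has order divisible by $\ell$. By
(4) this forces $\ell=3$, $m=3$, $n=3$, and $\epsilon=0$. But then
$\Lambda$ is Cartier at $o$, so $W_0^*$ is locally the product of $\C^*$
and the singularity $\frac13(1,1)$. This contradicts $K_{W_0}\sim0$. Hence
$D_x$ is a 2-group, and so it is cyclic. The same count for $\ell=2$ gives
$\rk_2\Theta=2$ and $m=3$.

{\sl Step 3: the contradiction.} Write the 2-part of $\Theta$ as
$\Z/2^a\times\Z/2^b$ with $a\ge b\ge1$. If $a\ge2$, the number of its
cyclic subgroups of order $2^a$ is $2^b$ or $3\cdot2^{a-1}$, which is even.
On the other hand these subgroups must be the images of the three conjugate
groups $D_x$, $x\in\Xi$, so their number is 1 or 3. Thus $a=b=1$. Now (3)
gives $|D_x|^3\le16|D_x|$, and the points of $\Xi$ are of type
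$\frac12(1,1)$ or $\frac14(1,1)$.

Each of the three characters of $\Theta$ of order 2 defines a rational
double cover of $\tilde P$. Its branch divisor $2L$ is a union of disjoint
exceptional $(-2)$-curves and $(-4)$-curves. If there are $j$ of the
former, then
$$1=\chi(\cO)=2+\tfrac12L\cdot(L+K_{\tilde P})=2-j/4.$$
So $j=4$, and the branch divisor is the whole exceptional locus. As
$\Pic\tilde P$ has no torsion, only one character can have this property.
This is the desired contradiction. \done

\begin{stat}{Lemma 6.3}
The numbers $k_i$ are pairwise coprime, and the curves $\Delta_i$ are
rational and $G$-invariant.
\end{stat}

\pf By Proposition 6.2 we have $\Theta=0$. Let $\Delta^\ell$ be the union
of the $\Delta_i$ for which the prime $\ell$ divides $k_i$. The set
$\bigcup_{e\ge1}P_e$ is the disjoint union of $\Delta^\ell$ and, possibly,
the singular point of $P$. So $H^1(\Delta^\ell,\Fl)=0$ by Lemma 5.3. Hence
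the components of $\Delta^\ell$ are rational and form no cycles. Any two of
them meet. If there were several, they would therefore all pass through a
unique common point. This point would be fixed by $H$, contrary to Lemma
6.1. \done

\sect{7. Main theorem.}
Write $P=\Proj\C[x_0,x_1,x_2]$ with weights $1,1,n$. There are two
possibilities.

(I) $P=\PP^2$, and $H$ has no fixed point on it.

(II) $H$ fixes $o=(0:0:1)$. By complete reducibility we may then suppose
that it also preserves the curve $x_2=0$.

Let $\Phi_i$ be an equation of $\Delta_i$. Changing $\Lambda$ by a
principal divisor, we have $\Lambda=c\{x_0=0\}+\sum(b_i/k_i)\Delta_i$ with
$c\in\Z$. Consider the three-dimensional complete intersection
$$\Omega=\C[x_0,x_1,x_2,y_1,y_2,\dots]/(y_i^{k_i}-\Phi_i).$$
It is graded by the group $\mathcal M$ with generators $\xi=\deg x_0$ and
$\eta_i=\deg y_i$ and relations $k_i\eta_i=(\deg\Phi_i)\xi$. Put
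$\lambda=c\xi+\sum b_i\eta_i$. The monomials $\prod y_i^{e_i}$ with
$0\le e_i<k_i$ are a basis of $\Omega$ over $\C[x_0,x_1,x_2]$, and this
identifies $\Omega_{m\lambda}$ with $H^0(P,\lfloor m\Lambda\rfloor)$. Hence
$R=\Omega^Q$, where $Q$ is the finite group of characters of
$\mathcal M/\Z\lambda$. In case (II) let $C\subset\Spec\Omega$ be the curve
$x_0=x_1=0$. Since $o\notin\Delta$, we can scale the $\Phi_i$ so that $C$
is given by equations $y_i^{k_i}=x_2^{r_i}$.

\begin{stat}{Lemma 7.1}
In case {\rm (I)} the group $Q$ is trivial. In case {\rm (II)} the curve
$C$ is reduced and irreducible, and $Q$ is either trivial or generated by
the map that changes the signs of $x_0,x_1$ and fixes the other variables.
\end{stat}

\pf By Lemma 6.3 the elements $\xi$ and $\lambda$ generate $\mathcal M$. So
$Q$ is cyclic and acts faithfully by scalars on the variables of degree
$\xi$. By Lemma 5.2, $W_0^*$ has no nontrivial connected unramified cyclic
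covers. Therefore $Q$ is generated by the elements that fix some point of
$\Spec\Omega$ other than the origin. In case (I) only the identity does so.

In case (II) a nontrivial such element fixes a point of $C\setminus0$,
where $x_2$ and all $y_i$ are nonzero. So $Q$ fixes these variables. Then
$C\setminus0$ is the fiber of $W_0^*\to P$ over $o$, which is one orbit of
$\C^*$. Thus $C$ is irreducible. It is reduced, being a generically smooth
complete intersection. Along $C\setminus0$ the threefold $W_0$ has
transversal type $\frac1{|Q|}(1,1)$, and $K_{W_0}\sim0$ gives $|Q|\le2$.
\done

\begin{stat}{Proposition 7.2}
In case {\rm (c)} the action of $G$ is linearizable.
\end{stat}

\pf We shall repeatedly pass from $R$ to $A$ in the standard way. Given a
graded presentation of $R$ that is equivariant for a subgroup of $G$, we
lift its generators equivariantly to $A$. The lifts generate $A$, and a set
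of defining relations is obtained by adding terms of lower degree to the
given ones. In particular, if $R$ is a polynomial ring, then a
$G$-invariant minimal graded space of generators lifts to a coordinate
system in which $G$ is linear. This settles case (I) when $\Delta=0$.

In the remaining cases we single out a 2-subgroup $V\subset[G,G]$. In case
(I) the curve $\Delta_1$ is not a line, since an invariant line would give
a fixed point. So the image of $H$ in $\mathrm{PGL}_3$ acts faithfully on
the residual rational curve $\Delta_1$. It is therefore $\Alt_4$ or
$\Alt_5$, and being irreducible it comes from the rotation group of a
tetrahedron or an icosahedron. In case (II), $H$ acts through $\Alt_4$ or
$\Alt_5$ on the residual exceptional curve over $o$, which has coordinates
$(x_0:x_1)$. In both cases let $H_{\mathrm t}\subset H$ be the preimage of
$\Alt_4$, and let $V$ be its commutator subgroup.

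The $\Phi_i$ are semi-invariant, and a graded automorphism of $R$ that is
trivial on $P$ comes from $\C^*$. So each element of $H_{\mathrm t}$ acts
on $R$ through an automorphism of $\Omega$ that is linear in the $x_j$ and
diagonal in the $y_i$. Taking commutators, we see that $V$ fixes the $y_i$.
In case (I) it acts on $x_0,x_1,x_2$ as the four-group of rotations. In
case (II) it fixes $x_2$ and is induced by the quaternion group acting on
$x_0,x_1$. Thus $V$ is a four-group, except in case (II) with $|Q|=1$,
where it is the quaternion group. It preserves the volume form of $X$, and
a four-group in $\mathrm{SL}_3$ fixes no nonzero vector. So when $V$ is a
four-group, the fixed scheme $X^V$ is a single reduced point.

Consider case (I) with $\Delta\ne0$. Here $R=\Omega$, and $X^V$ is the
subscheme $x_0=x_1=x_2=0$. It is defined by polynomials in the $y_i$ with
leading forms $y_i^{k_i}$. Its length is $\prod k_i>1$, a contradiction.

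In case (II) we claim that $\C[C]$ is a polynomial ring in one variable.
Lift the relations $y_i^{k_i}-\Phi_i$ of $R$ to $A$, and set all generators
other than $x_2$ and the $y_i$ equal to zero. We get polynomials whose
leading forms $y_i^{k_i}-x_2^{r_i}$ are a regular sequence. They define a
curve $\tilde C$ such that the graded ring of $\C[\tilde C]$ is the domain
$\C[C]$.

If $|Q|=1$, then $\tilde C=X^V$, so $\C[\tilde C]=\C[s]$ by Smith theory.
As the graded ring is a domain, it is generated by the leading form of $s$.
If $|Q|=2$, then $R$ has generators
$z=(z_1,z_2,z_3)=(x_0^2,x_0x_1,x_1^2)$, $x_2$, and the $y_i$, with the
additional relation $q(z)=z_1z_3-z_2^2$. The fixed scheme $X^V=\{z=0\}$ is
now cut out on $\tilde C$ by one function $a$, which comes from the lift of
$q$. Thus $\C[\tilde C]/(a)=\C$. Since $\C[C]$ is a domain, it follows that
$\C[C]/(\bar a)=\C$ for the leading form $\bar a$ of $a$. So
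$\C[C]=\C[\bar a]$, and the claim is proved.

Consequently $\Omega=\C[x_0,x_1,y]$, where $y$ is one of the generators
$x_2,y_i$. If $|Q|=1$, then $R$ is a polynomial ring and we are done. If
$|Q|=2$, then $R=\C[z,y]/(q)$. The span of the $z_j$ is $G$-invariant,
being the part of lowest degree in the ideal of the singular locus. We may
replace $y$ by a homogeneous $G$-semi-invariant generator. Lifting
$G$-equivariantly we get $A=\C[z,y]/(\Psi)$, where $\Psi-q$ has degree at
most one in $z$. Both $y$ and $\Psi$ are semi-invariant under $G$, hence
invariant under $V$. As $V$ fixes no nonzero linear form in $z$, we have
$\Psi=q(z)-p(y)$. Since $X^V=\{z=0,\ p(y)=0\}$ is a reduced point, $p$ has
degree one. Hence $A=\C[z_1,z_2,z_3]$. \done

{\bf Proof of Theorem 1.} One of the three cases of Proposition 2.4 occurs.
They are treated in Propositions 3.5, 4.2, and 7.2. \done

{\bf Remark 7.3.} (1) Theorem 1 applies to every finite group of
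automorphisms of $\C^3$ that has a fixed point with irreducible tangent
representation. Indeed, a group with an abelian subgroup of index at most 2
has no irreducible representation of degree 3.

(2) By Theorem 1 and [KrRu], a reductive group with a faithful
non-linearizable action on $\C^3$ must be finite and must have an abelian
subgroup of index at most 2. We prove nothing about these remaining groups,
which include the cyclic and the dihedral ones. For them Lemma 2.2 fails,
and Proposition 3.4 no longer forces $\Gamma'$ to be empty.

\begin{center} REFERENCES \end{center}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, {\em Existence of
minimal models for varieties of log general type}, J. Amer. Math. Soc.
{\bf 23} (2010), 405--468.

[Be] G. Belousov, {\em The maximal number of singular points on log del
Pezzo surfaces}, J. Math. Sci. Univ. Tokyo {\bf 16} (2009), 231--238.

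[Bre] G. Bredon, {\em Introduction to Compact Transformation Groups},
Academic Press, 1972.

[Bri] E. Brieskorn, {\em Rationale Singularit\"aten komplexer Fl\"achen},
Invent. Math. {\bf 4} (1968), 336--358.

[De] M. Demazure, {\em Anneaux gradu\'es normaux}, in ``Introduction \`a la
th\'eorie des singularit\'es II'', Hermann, Paris, 1988, 35--68.

[Fr] G. Freudenburg, {\em Algebraic Theory of Locally Nilpotent
Derivations}, 2nd ed., Springer, 2017.

[FrMJ] G. Freudenburg, L. Moser-Jauslin, {\em A nonlinearizable action of
$S_3$ on $\C^4$}, Ann. Inst. Fourier {\bf 52} (2002), 133--143.

[Fu] O. Fujino, {\em Fundamental theorems for the log minimal model
program}, Publ. Res. Inst. Math. Sci. {\bf 47} (2011), 727--789.

[Kal] S. Kaliman, {\em Free $\C_+$-actions on $\C^3$ are translations},
Invent. Math. {\bf 156} (2004), 163--173.

[Kam] T. Kambayashi, {\em Automorphism group of a polynomial ring and
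algebraic group action on an affine space}, J. Algebra {\bf 60} (1979),
439--451.

[Ki] T. Kishimoto, {\em Affine threefolds whose log canonical bundles are
not numerically effective}, J. Pure Appl. Algebra {\bf 208} (2007),
189--204.

[KKMR] S. Kaliman, M. Koras, L. Makar-Limanov, P. Russell,
{\em $\C^*$-actions on $\C^3$ are linearizable}, Electron. Res. Announc.
Amer. Math. Soc. {\bf 3} (1997), 63--71.

[Ko04] J. Koll\'ar, {\em Seifert $G_m$-bundles}, arXiv:math/0404386.

[Ko05] J. Koll\'ar, {\em Einstein metrics on five-dimensional Seifert
bundles}, J. Geom. Anal. {\bf 15} (2005), 445--476.

[Ko13] J. Koll\'ar, {\em Singularities of the Minimal Model Program},
Cambridge Univ. Press, 2013.

[KoMo] J. Koll\'ar, S. Mori, {\em Birational Geometry of Algebraic
Varieties}, Cambridge Univ. Press, 1998.

[KrKu] H. Kraft, F. Kutzschebauch, {\em Equivariant affine line bundles and
linearization}, Math. Res. Lett. {\bf 3} (1996), 619--627.

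[KrPo] H. Kraft, V. Popov, {\em Semisimple group actions on the three
dimensional affine space are linear}, Comment. Math. Helv. {\bf 60} (1985),
466--479.

[KrRu] H. Kraft, P. Russell, {\em Families of group actions, generic
isotriviality, and linearization}, Transform. Groups {\bf 19} (2014),
779--792.

[LaPr] S. Lamy, P. Przytycki, {\em Presqu'un immeuble pour le groupe des
automorphismes mod\'er\'es}, Ann. H. Lebesgue {\bf 4} (2021), 605--651.

[Mil] J. Milnor, {\em Singular Points of Complex Hypersurfaces}, Princeton
Univ. Press, 1968.

[MiSu] M. Miyanishi, T. Sugie, {\em Affine surfaces containing cylinderlike
open sets}, J. Math. Kyoto Univ. {\bf 20} (1980), 11--42.

[ML] L. Makar-Limanov, {\em On the hypersurface $x+x^2y+z^2+t^3=0$ in
$\C^4$ or a $\C^3$-like threefold which is not $\C^3$}, Israel J. Math.
{\bf 96} (1996), 419--429.

[Sc] G. Schwarz, {\em Exotic algebraic group actions}, C. R. Acad. Sci.
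Paris {\bf 309} (1989), 89--94.
\par}

\end{document}
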